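\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand\bI{\mathbb{I}}\newcommand\bJ{\mathbb{J}}\newcommand\bT{\mathbb{T}}
\newcommand\bZ{\mathbb{Z}}\newcommand\bQ{\mathbb{Q}}\newcommand\bF{\mathbb{F}}
\newcommand\cC{\mathcal{C}}\newcommand\cD{\mathcal{D}}\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}\newcommand\cL{\mathcal{L}}\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}\newcommand\cP{\mathcal{P}}\newcommand\cQ{\mathcal{Q}}
\newcommand\sF{\mathscr{F}}
\newcommand\gb{\mathfrak{b}}\newcommand\gh{\mathfrak{h}}\newcommand\gm{\mathfrak{m}}
\newcommand\gn{\mathfrak{n}}\newcommand\gp{\mathfrak{p}}
\newcommand\HH{\mathrm{H}}\newcommand\Fr{\mathrm{Fr}}\newcommand\Gr{\mathrm{Gr}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Frac}{Frac}
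\DeclareMathOperator{\chr}{char}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{THM}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[The cyclotomic adjoint main conjecture]{Congruence ideals and the cyclotomic adjoint main conjecture for Hida families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\geq5$. We show that Ohta's pairing gives a generator of the congruence ideal of every primitive Hida family, once the coefficient ring is large enough. For families without complex multiplication, we prove that the product of this generator with the Schmidt--Hida $p$-adic $L$-function is a characteristic series of the adjoint Selmer group over the cyclotomic $\bZ_p$-extension. This is the two-variable main conjecture of Hida, Tilouine and Urban. No hypothesis is made on the residual Galois representation.
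\end{abstract}
\maketitle

\section{Introduction}

The critical values of the adjoint $L$-function of a newform $f$ can be normalized either by the Petersson norm $\langle f,f\rangle$ or by the product $\Omega^+\Omega^-$ of Shimura periods. The $p$-adic $L$-functions of Schmidt \cite{Sch} and Hida \cite{Hi90} use the first normalization, while Selmer groups should be governed by the second. Maksoud \cite{Mak} interpolated the ratio of the two along a Hida family $F$. When the residual representation $\bar\rho_F$ is absolutely irreducible and $p$-distinguished, which is his condition (CR), he obtains a generator $L_p(\ad F)$ of the congruence ideal. Under a stronger condition he relates it to the adjoint Selmer group over $\bQ$.

The product of $L_p(\ad F)$ with the Schmidt--Hida function is thus the correctly normalized function of the weight and cyclotomic variables. The main conjecture of Coates and Schmidt \cite{CS}, in the two-variable form of Hida, Tilouine and Urban \cite{HTU}, predicts that it is a characteristic series of the adjoint Selmer group over the cyclotomic $\bZ_p$-extension $\bQ_\infty$. Urban \cite{Ur01,Ur06} obtained lower bounds for this group from Eisenstein congruences, under hypotheses on $\bar\rho_F$. Beilinson--Flach classes give upper bounds for certain non-trivial twists of the adjoint, by work of Loeffler--Zerbes \cite{LZ19} and, in families, of Kundu--Ray--Vigni \cite{KRV}. For the adjoint itself, Loeffler--Zerbes \cite{LZ23} obtained the upper bound for a single form up to powers of $p$; see also the Euler system of Sangiovanni Vincentelli--Skinner \cite{SS}. In this article we remove (CR) from the construction of $L_p(\ad F)$, and we prove the two-variable conjecture integrally, with no assumption on $\bar\rho_F$.

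Fix $p\geq5$ and an isomorphism $\mathbb C\simeq\overline\bQ_p$. Let $F=\sum a_nq^n$ be a primitive Hida family of tame level $N$, with coefficients in a normal domain $\bI$ finite and flat over $\Lambda=\bZ_p[[1+p\bZ_p]]$. Put $\cK=\Frac\bI$. We call $\nu\colon\bI\to\overline\bQ_p$ \emph{crystalline} if $F_\nu$ is the ordinary stabilization of a newform $f$ of level $N$ and weight $k\geq2$. We then write $\alpha,\beta$ for the roots of the Hecke polynomial of $f$ at $p$, with $\alpha$ a unit, and we put
\[\cE(f)=(1-\beta/\alpha)(1-\beta/p\alpha).\]
Let $V$ be the $F$-eigenspace in the $\bI$-adic cohomology of the curves $X_1(Np^r)$, and let $V^\pm$ be its eigenspaces for complex conjugation.

\begin{THM}\label{thm1}
Let $F$ be any primitive Hida family. After replacing $\bI$ by a finite extension, $V^+$ and $V^-$ are free of rank one. Let $\xi^\pm$ be bases. Then the value $L_p(\ad F)=(\xi^+,\xi^-)$ of Ohta's pairing generates the congruence ideal of $F$. It satisfies the interpolation formula of \cite[Thm.~2.3.7]{Mak} at every arithmetic point $\nu$, for the periods $\Omega^\pm_\nu$ defined by the specializations of $\xi^\pm$.
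\end{THM}

At a crystalline point the formula reads
\[\nu(L_p(\ad F))=u_f\,\cE(f)\,\frac{\langle f,f\rangle}{\Omega^+_\nu\Omega^-_\nu},\]
where $u_f$ is an explicit $p$-adic unit and the norm is taken on $\Gamma_1(N)$. The ratios of the $\Omega_\nu^\pm$ to the $p$-normalized periods have bounded valuation. Under (CR) they are units, and no extension of $\bI$ is needed.

Let $\Gamma=\Gal(\bQ_\infty/\bQ)$ and $\bI_\infty=\bI[[\Gamma]]$. Let $\cL_p(\ad F)\in\bI_\infty\otimes_\bI\cK$ be the Schmidt--Hida function (see \S\ref{sec:analytic}), and set
\[L_\infty(\ad F)=L_p(\ad F)\cdot\cL_p(\ad F).\]
At a crystalline point and a character $\chi\neq1$ of $\Gamma$ of conductor $p^n$, it takes the value
\[u_f\,\frac{(k-2)!}{4^k}\Big(\frac{\beta}{p\alpha}\Big)^nG(\chi)\,\frac{L(\ad f\otimes\chi^{-1},0)}{\pi^{k-1}\,\Omega^+_\nu\Omega^-_\nu},\]
where $G(\chi)$ is the Gauss sum.

Let $V_{\ad}$ be the module of traceless endomorphisms of $V$. Let $\gb\subset V_{\ad}$ be the stabilizer of the ordinary line, and let $\gn$ be the set of nilpotent elements of $\gb$. With $D=V_{\ad}\otimes_\bI\bI^\vee$ and $D_p=(V_{\ad}/\gn)\otimes_\bI\bI^\vee$, Greenberg's Selmer group is
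\[\Sel_\infty(\ad F)=\ker\Big[\HH^1(\bQ_\infty,D)\to\prod_{w\nmid p}\HH^1(I_w,D)\times\prod_{w\mid p}\HH^1(I_w,D_p)\Big].\]
The group $\Gamma$ acts contragrediently on its Pontryagin dual.

\begin{THM}\label{thm2}
Let $F$ be a twist-minimal primitive Hida family without complex multiplication, and let $\bI$ be as in Theorem \ref{thm1}. Then $L_\infty(\ad F)$ lies in $\bI_\infty$, the $\bI_\infty$-module $\Sel_\infty(\ad F)^\vee$ is torsion, and
\[\chr_{\bI_\infty}\Sel_\infty(\ad F)^\vee=L_\infty(\ad F)\cdot\bI_\infty.\]
\end{THM}

Here $\bar\rho_F$ may be reducible, dihedral, or scalar at $p$. Every family has a twist-minimal twist with the same adjoint representation, so twist-minimality only fixes the normalization. The main conjecture in the weight variable appears as the leading term at the trivial character of $\Gamma$ (Remark \ref{rem:weight}).

Theorem \ref{thm2} specializes without any error term. Let $f$ correspond to a crystalline point with values in the ring of integers $\cO$ of a finite extension of $\bQ_p$. Let $\eta_f\subset\cO$ be the congruence ideal of its ordinary stabilization, and let $V_f$ be the eigenspace of this stabilization in the specialized cohomology. We define $\Sel_\infty(\ad f)$ from $V_f$ as above, and we write $\cL_p(\ad f)$ for Schmidt's function.

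\begin{THM}\label{thm3}
Let $f$ be a twist-minimal newform of weight $k\geq2$ without complex multiplication, and let $p\geq5$ be an ordinary prime not dividing its level. Then $\Sel_\infty(\ad f)^\vee$ is torsion and
\[\chr_{\cO[[\Gamma]]}\Sel_\infty(\ad f)^\vee=\eta_f\,\cE(f)^{-1}\cL_p(\ad f)\cdot\cO[[\Gamma]].\]
\end{THM}

We do not treat the primes $2$ and $3$, the main conjecture for CM families, or twists of the adjoint by non-trivial powers of the Teichm\"uller character.

As in \cite{HTU}, we prove one divisibility and then compare leading terms at the trivial zero. The lower bound for the algebraic leading term is a form of Wiles' inequality between cotangent spaces and congruence modules \cite{Wi}. We prove it one height one prime at a time, on a space that also records the ordinary line. For the divisibility we use the Beilinson--Flach classes of \cite{LLZ,KLZ} for $F$ and its conjugate family, with two \emph{independent} weights. We restrict to the diagonal only at the end, using Dasgupta's factorization \cite{Das}.

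Kolyvagin's method does not apply to this tensor product. We use instead auxiliary tame variables, patched along an ultrafilter, and we make the resulting Bockstein maps generic by means of commutators. This device appears in the work of Xu \cite{Xu}, who traces it to a manuscript of OpenAI and to Fan--Wan (see \cite[\S1.5, \S1.7]{Xu}). He treats the $\mu$-invariant of a residually irreducible representation over $\cO[[\Gamma]]$. We need a version with local conditions, over rings of higher dimension, for representations that are only generically irreducible.

Section \ref{sec:2} contains the proof of Theorem \ref{thm1} and the analytic facts we need. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{sec:3}. The Euler system bound is proved in Appendix \ref{app}.

\subsection*{Notations}
We write $G_v\supset I_v$ for decomposition and inertia groups, $\Fr_v$ for an arithmetic Frobenius, and $\mathsf c$ for a complex conjugation. The eigenspaces of $\mathsf c$ on a module $M$ are $M^\pm$. The residue field of a prime ideal $P$ is $k(P)$. We let $\gamma\in\Gamma$ correspond to $1+p$, and we put $t=\gamma-1$. The inverse of the tautological character $G_\bQ\to\bZ_p[[\Gamma]]^\times$ is denoted by $\Psi$, and $\Psi_\ell=\Psi(\Fr_\ell)$. We fix $\sigma\in I_p$ with cyclotomic character $1+p$, and a Frobenius element $\phi\in G_p$ fixing $\mu_{p^\infty}$. Finally, $\partial$ is the derivation of $\cK$ that extends the continuous derivation $[1+p]\mapsto[1+p]$ of $\Lambda$.

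\section{Construction of the $p$-adic $L$-functions}\label{sec:2}

\subsection{Congruence ideals}
Let $\gh$ be Hida's cuspidal Hecke algebra of tame level $N$, with scalars extended to $\bI$, and let
\[\cM=\varprojlim_r e^*\HH^1(X_1(Np^r)_{\overline\bQ},\bZ_p(1))\otimes_\Lambda\bI.\]
Here $e^*$ is the anti-ordinary projector, and the conventions are those of \cite[\S7]{KLZ}. Both $\gh$ and $\cM$ are free over $\bI$. The following results of Ohta hold with no residual hypothesis (\cite{Oh95,Oh00}; see also \cite[Thm.~2.3.1]{Mak} and \cite[\S7.2, \S7.4]{KLZ}).
\begin{itemize}
\item There is a perfect pairing $(\cdot,\cdot)\colon\cM^+\times\cM^-\to\bI$ for which $\gh$ is self-adjoint.
\item There is an exact sequence $0\to\sF^+\to\cM\to\sF^-\to0$ of $\gh[G_p]$-modules with $\sF^+\simeq\gh$. The quotient $\sF^-$ is unramified, and $\Fr_p$ acts on it by the Hecke operator at $p$. The $\Lambda$-adic Eichler--Shimura map identifies $\sF^-$ with the module $\Hom_\bI(\gh,\bI)$ of $\bI$-adic cusp forms.
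\end{itemize}
The last identification is canonical only over $W(\overline\bF_p)$. This does not affect statements about ideals, and we omit it from the notation.

Let $F$ be a normalized eigenform whose system of eigenvalues $\lambda\colon\gh\to\bI$ splits off a factor $\cK$ of $\gh\otimes\cK$, with idempotent $e_F$. Primitive families have this property. The congruence ideal is $\eta_F=\{x\in\bI:xe_F\in\gh\}$. It is divisorial, because $\gh$ is free. We put $V=\cM[\ker\lambda]$ and $\sF^\pm V=\sF^\pm[\ker\lambda]$. Thus $\sF^+V\simeq\eta_F$ and $\sF^-V=\bI\cdot F$.

\begin{proposition}\label{prop:cong}
Let $\cO$ be either the localization of $\bI$ at a height one prime or, for primitive $F$, the valuation ring attached to a crystalline point. Form $\eta_F$, $V$ and $\sF^\pm V$ after extending the scalars of $\gh$ and $\cM$ to $\cO$. Let $L$ be the pairing of bases of $V^+$ and $V^-$. Then
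\[\eta_F=L\cO,\qquad e_F\cM=L^{-1}V,\qquad e_F\sF^\pm=L^{-1}\sF^\pm V,\]
and $V\to\sF^-V$ is surjective.
\end{proposition}

\begin{proof}
The module $V^\mp$ is a direct summand of $\cM^\mp$, so the pairing identifies $e_F\cM^\pm$ with its dual. Hence $e_F\cM=L^{-1}V$. If $xe_F\in\gh$, then $xe_F\cM\subset V$, so $L$ divides $x$. Conversely, $Le_F$ preserves $\cM$, and therefore preserves the saturated submodule $\sF^+\simeq\gh$. It follows that $Le_F\in\gh$. This proves $\eta_F=L\cO$ and the formula for $e_F\sF^+$.

For $\psi\in\Hom(\gh,\cO)$ we have $e_F\psi=\psi(e_F)\lambda$. Since $Le_F$ is a primitive vector of $\gh$, this gives the formula for $e_F\sF^-$. The last assertion follows because $e_F\cM\to e_F\sF^-$ is onto.
\end{proof}

A saturation argument of this kind is used in \cite{ARS} to compare congruence numbers with modular degrees. The next lemma is well known.

\begin{lemma}\label{lem:class}
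The divisor class group of $\bI$ is torsion.
\end{lemma}

\begin{proof}
We may assume that $\bI$ is not regular. Let $Z$ be a resolution of its spectrum \cite{Li}. The intersection form on the exceptional curves is negative definite. So a multiple of any divisor class comes from a line bundle $\mathscr L$ on $Z$ of degree zero on all these curves. Let $E$ be an effective exceptional divisor with $-E$ ample. For large $n$ we have $\HH^1(E,\cO_E(-nE))=0$, so $\mathrm{Pic}((n+1)E)\to\mathrm{Pic}(nE)$ is injective. As the residue field is finite, the numerically trivial line bundles on $nE$ form a finite group. Hence a fixed power of $\mathscr L$ is trivial on every $nE$, and therefore on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The modules $V^\pm$ are reflexive of rank one. If $n$ times a divisor is the divisor of $x$, then that divisor becomes principal in the normalization of $\bI$ in $\cK(x^{1/n})$. The formation of $V^\pm$ commutes with such extensions up to reflexive hull. So Lemma \ref{lem:class} gives the first assertion. By Proposition \ref{prop:cong}, the divisorial ideals $\eta_F$ and $(\xi^+,\xi^-)\bI$ agree at every height one prime. Hence they are equal.

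The coordinates of $\xi^\pm$ in a basis of $\cM$ generate an ideal contained in no height one prime, and this ideal contains a power of $p$. The specializations of $\xi^\pm$ are therefore non-zero, and divisible only by bounded powers of $p$. They define periods as in \cite[Def.~2.3.5]{Mak}. The computation in the proof of \cite[Thm.~2.3.7]{Mak} uses only this definition and the interpolation property of Ohta's pairing, so it applies unchanged.
\end{proof}

\subsection{Galois representations and change of level}
From now on $F$ and $\bI$ are as in Theorem \ref{thm2}. Then $V$ and $\sF^\pm V$ are free. Let $\rho$ be the action of $G_\bQ$ on $V$, and let $\chi^\pm$ be the characters of $G_p$ on $\sF^\pm V$. If $\epsilon$ is the prime-to-$p$ part of the tame character, then
\[\chi^-(\sigma)=1,\quad\chi^-(\phi)=a_p,\quad\chi^+(\sigma)=(1+p)[1+p],\quad\chi^+(\phi)=\epsilon(p)a_p^{-1}.\]
The element $a_p$ is not constant, since $\alpha$ has complex absolute value $p^{(k-1)/2}$. As $F$ has no complex multiplication, the Zariski closure of $\rho(G_\bQ)$ contains $\SL_2$.

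\begin{lemma}\label{lem:galois}
\begin{enumerate}
\item If $\gp$ is a height one prime of $\bI$ containing $p$, then $V\otimes k(\gp)$ is absolutely irreducible.
\item $V\otimes\overline\cK$ has only one $G_p$-stable line.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\rho$ is odd, it suffices to prove irreducibility. Suppose that the constituents are characters $\chi_1,\chi_2$, restricting to $\chi^-,\chi^+$ on $G_p$. The ratio $\chi_1/\chi_2$ has infinite order on $I_p$. It cuts out the cyclotomic $\bZ_p$-extension $K_\infty$ of an abelian field. Ribet's lemma \cite{Ri} gives a lattice whose reduction is a non-split extension of $\chi_2$ by $\chi_1$. The ordinary line splits this extension over $G_p$.

We obtain a non-zero equivariant homomorphism $G_{K_\infty}\to k(\gp)(\chi_1/\chi_2)$, unramified outside $N$. Its image is infinite and has exponent $p$. The finitely many places above $N$ each contribute a cyclic inertia group. So $K_\infty$ has an infinite unramified abelian extension of exponent $p$, contrary to \cite{FW}.

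(2) We follow Ghate--Vatsal \cite{GV}. Suppose that $\rho|_{G_p}$ splits generically. There are infinitely many height one primes at which $\chi^+|_{I_p}$ has finite order greater than $5$. At almost all of them $\rho$ is irreducible and split at $p$, hence Hodge--Tate of weights $(0,0)$. By Pan's theorem \cite[Thm.~6.2.2]{Pan}, an irreducible pro-modular representation with these weights comes from a form of weight one. The projective image is then finite and contains an element of order greater than $5$, so it is dihedral. Thus $\rho(g^2)$ and $\rho(h^2)$ commute modulo infinitely many primes, for all $g,h$. They commute identically, which is absurd.
\end{proof}

By twist-minimality, at each $\ell\mid N$ the family is a principal series with exactly one ramified character, an unramified twist of the Steinberg representation, or supercuspidal. In the first two cases $a_\ell$ is a unit, and in the third $a_\ell=0$. Let $\Sigma_e$ be the set of supercuspidal primes at which the representation is invariant under the unramified quadratic twist. The polynomial $\det(1-X\Fr_\ell)$ on the $I_\ell$-coinvariants of $V_{\ad}\otimes\cK$ is
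\[P_\ell(X)=\begin{cases}1-X&\text{in the principal series case,}\\1-X/\ell&\text{in the Steinberg case,}\\1+X&\text{if $\ell\in\Sigma_e$,}\\1&\text{otherwise.}\end{cases}\]
The polynomial $P_\ell^*$ on the invariants is the same, except that it is $1-\ell X$ in the Steinberg case. So $P^*_\ell(\ell)$ and $P_\ell(\ell^{-1})$ differ by a unit. The same formulas hold at crystalline points. We put
\[c_N=\varphi(N)\prod_{\ell\in\Sigma_e}(1+\ell^{-1}).\]
Let $F_\Sigma=\sum_{(n,N)=1}a_nq^n$. It is an eigenform of level $N_\Sigma=N\prod\ell$, where the product is over the primes $\ell\mid N$ with $a_\ell\neq0$.

\begin{proposition}\label{prop:level}
The local component of the Hecke algebra of level $N_\Sigma$ attached to $F_\Sigma$ is reduced. It is generated over $\bI$ by $U_p$ and the traces of its Galois representation. Moreover,
\[\eta_{F_\Sigma}=L_p(\ad F)\prod_{\ell\mid N,\ \ell\notin\Sigma_e}P_\ell(\ell^{-1})\cdot\bI.\]
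\end{proposition}

\begin{proof}
Let $G$ be a primitive family of level $N_G$ contributing to this component, and let $\ell\mid N$. Let $d$ be the dimension of the $I_\ell$-invariants of its representation. The integer $\ord_\ell N_G+d-2$ is the Swan conductor, which depends only on $\bar\rho_F^{\,\mathrm{ss}}$. Hence $\ord_\ell(N_\Sigma/N_G)=d$. On the $\ell$-old forms of $G$, the operator $U_\ell$ therefore has $d$ unit eigenvalues and the simple eigenvalue $0$. So $G$ contributes a single line to the component, and $U_\ell=0$ on it. This gives the first two assertions.

Let $V_\Sigma$ be the eigenspace of $F_\Sigma$. The proof of \cite[Prop.~3.1.3]{Mak} constructs a Galois-equivariant map $\varepsilon^{\mathbf t}\colon V\to V_\Sigma$ that multiplies Ohta's pairing by a unit times $\prod_{\ell\notin\Sigma_e}P_\ell(\ell^{-1})$. At each prime dividing $N_\Sigma/N$, it is a combination with unit coefficients of the two degeneracy pull-backs. That computation does not use (CR). By Proposition \ref{prop:cong}, it remains to show that $\varepsilon^{\mathbf t}$ is an isomorphism at every height one prime $\gp$.

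If $p\notin\gp$, the multiplier is a unit at $\gp$. The adjoint of $\varepsilon^{\mathbf t}$ then provides a left inverse, and the claim follows. Suppose that $p\in\gp$. The Eichler--Shimura map is built from the Hodge--Tate map, which is functorial, and the Atkin--Lehner involution, which exchanges the degeneracy maps. So on $\sF^-$ the two pull-backs are $G(q)\mapsto G(q)$ and $G(q)\mapsto G(q^\ell)$, up to units. Thus $\varepsilon^{\mathbf t}$ sends $F$ to a unit multiple of $F_\Sigma$. By Proposition \ref{prop:cong}, $\varepsilon^{\mathbf t}$ is non-zero modulo $\gp$. By Lemma \ref{lem:galois}(1), it is an isomorphism at $\gp$.
\end{proof}

\subsection{The cyclotomic variable}\label{sec:analytic}
Let $f$ be a crystalline specialization. We write $\cL_p(\ad f)$ for the function $L_p(\mathrm{Sym}^2f\otimes\epsilon^{-1})$ of \cite[Thm.~2.3.2]{LZ19}, shifted by $k-1$ and restricted to characters of $\Gamma$. It vanishes at the trivial character. At $\chi\neq1$ of conductor $p^n$, it takes the non-zero value
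\[\frac{(k-2)!}{4^k}\Big(\frac\beta{p\alpha}\Big)^nG(\chi)\frac{L(\ad f\otimes\chi^{-1},0)}{\pi^{k-1}\langle f,f\rangle}.\]
Hida's function $\cL_p(\ad F)\in\bI_\infty\otimes\cK$ specializes to $\cE(f)^{-1}\cL_p(\ad f)$ (\cite{Hi90}, \cite[\S3]{Das}). In particular $t$ divides it.

\begin{proposition}\label{prop:anlead}
For all but finitely many crystalline $\nu$, the values at $\nu$ of
\[(L_\infty(\ad F)/t)|_{t=0}\qquad\text{and}\qquad c_N^{-1}\,\partial a_p\cdot L_p(\ad F)\]
are non-zero and have the same valuation.
\end{proposition}

\begin{proof}
Dasgupta \cite{Das} proved Greenberg's trivial zero formula for $\ad f$:
\[\frac{d}{ds}\cL_p(\ad f,s)\Big|_{s=0}=\pm\frac2{\alpha}\frac{da_p}{dk}\cdot\cE(f)\frac{(k-2)!\,L(\ad f,0)}{4^k\pi^{k-1}\langle f,f\rangle}.\]
By the functional equation and Hida's formula for $L(\ad f,1)$ (see \cite[Rem.~2.1.2]{Mak}), the last fraction is a unit times $c_N^{-1}$. It remains to note that $d/ds=\log(1+p)\,d/dt$ at $t=0$, that $d/dk=\log(1+p)\,\partial$, and that $\partial a_p\neq0$.
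\end{proof}

We now separate the two weights. Let $\cO_0$ be the integral closure of $\bZ_p$ in $\bI$. Choose a minimal prime of $\bI\widehat\otimes_{\cO_0}\bI$ inside the kernel of the multiplication map, and let $\bJ$ be the normalization of the quotient. It is a finite extension of $\cO_0[[X_1,X_2]]$. Subscripts $1$ and $2$ denote extension of scalars along the two maps $\bI\to\bJ$. Put $R=\bJ[[\Gamma]]$. Multiplication extends to a map $\Delta\colon R\to\bI'[[\Gamma]]$, where $\bI'$ is a normal domain finite over $\bI$.

Let $\ell\mid N$. The eigenvalues of $\Fr_\ell$ on the $I_\ell$-invariants and coinvariants of $\Hom(V_2,V_1)\otimes\Frac\bJ$ lie in $\bJ$, and $\Delta$ sends them to the corresponding eigenvalues for $\End(V)\otimes\cK$. This is clear in the principal series and Steinberg cases. In the supercuspidal case, an unramified twist of $\rho|_{G_\ell}$ has finite image and so has traces in $\cO_0$. Hence $V_1$ and $V_2$ are generically unramified twists of each other on $G_\ell$, and the claim follows. Let $\cP_\ell\in R$ be $\det(1-\Psi_\ell\Fr_\ell)$ on the coinvariants. Then
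\begin{equation}\label{eq:euler}
\Delta(\cP_\ell)=(1-\Psi_\ell)P_\ell(\Psi_\ell).
\end{equation}

Let $F^c$ be the primitive family attached to $F\otimes\epsilon^{-1}$. It has level $N$, and we write $V^c$ for its eigenspace. Let $\mathbf j$ be the universal character of $\bZ_p^\times$. There is a map $\bZ_p[[\bZ_p^\times]]\to R$ under which $V_1\otimes V_2^c(-\mathbf j)$ is generically isomorphic to $\Hom(V_2,V_1)(1)\otimes\Psi$. Let $\cL_p(F,F^c)$ be the image under this map of Hida's Rankin--Selberg function \cite{Hi88} at $1+\mathbf j$, normalized as in \cite[\S7.7]{KLZ}.

\begin{proposition}[Dasgupta]\label{prop:factor}
Up to a unit, we have
\[\Delta(\cL_p(F,F^c))=t^{-1}\prod_{\ell\mid N}(1-\Psi_\ell)\cdot\cL_p(\ad F).\]
\end{proposition}

\begin{proof}
The main theorem of \cite{Das} states that, on the diagonal, the primitive Rankin--Selberg function is the product of $\cL_p(\ad F)$ and the Kubota--Leopoldt zeta function. Our branch of the zeta function is one containing a pole, so it is a unit times $t^{-1}$.

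The function of \cite{KLZ} is imprimitive. For a pair of forms $f,g$, its factor at $\ell\mid N$ is $(1-a_\ell(f)a_\ell(g)\ell^{-s})^{-1}$. On the diagonal this gives $P_\ell(\Psi_\ell)^{-1}$ if $\ell\notin\Sigma_e$, and $1$ if $\ell\in\Sigma_e$. We compare with the primitive factor \eqref{eq:euler} and note that $1+\Psi_\ell$ is a unit.
\end{proof}

\section{The main conjecture}\label{sec:3}

\subsection{Selmer complexes}\label{sec:complexes}
Let $A$ be a complete noetherian local ring with finite residue field of characteristic $p$. Let $S\ni p$ be a finite set of primes, and let $G_S$ be the Galois group of the maximal extension of $\bQ$ unramified outside $S$ and $\infty$. A \emph{Selmer datum} consists of a finitely generated $A$-module $T$ with a continuous action of $G_S$, together with $G_v$-equivariant maps $T\to T_v$ to finitely generated modules, for $v\in S$. These maps need not be surjective. We put
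\[C(T)=\Cone\Big(C^\bullet(G_S,T)\to\bigoplus_{v\in S}C^\bullet(G_v,T_v)\Big)[-1].\]
The datum is \emph{free} if $T$ and the $T_v$ are free. In that case $C(T)$ is perfect, commutes with base change, and has Euler characteristic $-r(T)$, where
\[r(T)=\rk T^--\rk T_p.\]
The cup product identifies $R\Hom(C(T),A)[-3]$ with the complex $C^\perp(T)$ of $T^*(1)$ with local conditions $T_v^*(1)\to T^*(1)$. See \cite[Ch.~4--6]{Ne} and \cite[\S1.6]{FK}. The same facts hold after localizing at a prime where the modules are free.

Let $A$ be a normal domain. For a generically acyclic complex $C$ we put $\chr C=\prod_i\chr(\HH^iC)^{(-1)^i}$. If $C$ is perfect, this is the principal fractional ideal $\det^{-1}C$. It commutes with every base change that preserves generic acyclicity. We shall use the following rule.
\begin{itemize}
\item[(L)] If two data are identified over $\Frac A$, then at each height one prime the ratio of their lattices $\det^{-1}C(T)$ equals the ratio of their lattices $\det(T^-)\otimes\det(T_p)^{-1}$.
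\end{itemize}
To see this, compare both data with a common sublattice, and apply Tate's Euler characteristic formulas to the quotients \cite[\S7.8]{Ne}.

In the rest of this section, $S$ is the set of primes dividing $Np$. Let $\cC$ be the complex of the free datum over $\bI_\infty$ given by
\[T=V_{\ad}(1)\otimes\Psi,\qquad T_p=\Hom(\sF^+V,\sF^-V)(1)\otimes\Psi,\qquad T_\ell=0\ \ (\ell\mid N).\]
Let $\ell\mid N$. At a height one prime coming from $\bI$, the element $\Psi_\ell$ is transcendental over the residue field of that prime of $\bI$, so the cohomology of $G_\ell$ vanishes there. At the other height one primes it can be computed over $\cK$. We find
\begin{equation}\label{eq:local}
\chr\HH^1(G_\ell,T)=(P^*_\ell(\ell\Psi_\ell)),\qquad\chr\HH^2(G_\ell,T)=(P_\ell(\Psi_\ell)).
\end{equation}

\begin{proposition}\label{prop:selmer}
If $\cC$ is generically acyclic, then $\Sel_\infty(\ad F)^\vee$ is torsion, with characteristic ideal $\chr\cC\cdot\prod_{\ell\mid N}P_\ell(\Psi_\ell)^{-1}$. The same holds over $\cO[[\Gamma]]$ with $V_f$ in place of $V$.
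\end{proposition}

\begin{proof}
We work modulo modules with pseudo-null dual. Put $D_w=D$ for $w\mid N$, and $D_w=D_p$ for $w\mid p$. Poitou--Tate duality gives an exact sequence
\begin{multline*}
\HH^0(\bQ_\infty,D)\to\bigoplus_{w\mid Np}\HH^0(\bQ_{\infty,w},D_w)\to\HH^2(\cC)^\vee\\
\to\HH^1(\bQ_S/\bQ_\infty,D)\to\bigoplus_{w\mid Np}\HH^1(\bQ_{\infty,w},D_w)\to\HH^1(\cC)^\vee.
\end{multline*}
The dual of $\HH^0(\bQ_\infty,D)$ is a finitely generated torsion $\bI$-module. It is therefore pseudo-null, and so is its quotient $\HH^3(\cC)$. For a height one prime $P$ we have $\HH^0(G_S,T\otimes k(P))=0$. This follows from irreducibility if $P\cap\bI=0$, and from the presence of $\Psi$ otherwise. So the torsion module $\HH^1(\cC)$ is pseudo-null.

The Selmer group is the preimage of the unramified local classes. These vanish for $w\nmid p$, since the residue field has no $p$-extension. For $w\mid p$, the group $\HH^0$ and the group of unramified classes are the kernel and cokernel of $\Fr_w-1$ on the cotorsion module $D_p^{I_w}$. Their contributions cancel. The groups $\HH^0(\bQ_{\infty,w},D)$ for $w\mid\ell$ contribute $P_\ell(\Psi_\ell)$, by \eqref{eq:local} and local duality. The proof over $\cO$ is identical.
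\end{proof}

\subsection{The leading term}
Let $\mathbf C_\gn$ and $\mathbf C_\gb$ be the complexes of $T=V_{\ad}\otimes\Psi^{-1}$, where $T_\ell=0$ for $\ell\mid N$ and $T_p$ is the quotient by $\gn$ or by $\gb$. Let $C_\gb$ be the analogous complex of $V_{\ad}$ over $\bI$. Away from the maximal ideal of $\bI$, the difference of the diagonal entries identifies $\gb/\gn$ with $\bI$. There we have a triangle
\[\mathbf C_\gn\to\mathbf C_\gb\to C^\bullet(G_p,\bI_\infty(\Psi^{-1})).\]
The maximal pro-$p$ quotient of $G_p$ is free on $\phi$ and $\sigma$, and $\HH^2(G_p,\bF_p)=0$. So the last complex is
\begin{equation}\label{eq:split}
\bI_\infty\xrightarrow{(0,\,t)}\bI_\infty\oplus\bI_\infty
\end{equation}
in degrees $0$ and $1$, the two coordinates being evaluation at $\phi$ and $\sigma$. At $t=0$ these give maps $e_\phi,e_\sigma\colon C_\gb\to\bI[-1]$. Let $C_\phi$ and $C_\sigma$ be their fibres. The next result is a version of Hida's formula \cite{Hi00}.

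\begin{proposition}\label{prop:alglead}
The complexes $\cC$ and $C_\sigma$ are generically acyclic. Let $\Phi\in\bI_\infty$ generate $\chr\Sel_\infty(\ad F)^\vee$. Then $\Phi$ does not vanish identically at any non-trivial character of $\Gamma$ of finite order. It vanishes to order one along $t=0$, and
\[(\Phi/t)|_{t=0}\prod_{\ell\mid N}P_\ell(\ell^{-1})\cdot\bI=\partial a_p\cdot\chr C_\sigma.\]
\end{proposition}

\begin{proof}
Let $W$ be the rational adjoint representation at a crystalline point of weight $k\geq3$, and let $\chi$ be a character of $\Gamma$ of finite order. Newton--Thorne \cite[Thm.~B]{NT} proved that the adjoint Bloch--Kato Selmer group of a non-CM regular algebraic cuspidal representation of $\GL_2$ over a totally real field vanishes. Applied to the layers of $\bQ_\infty$, this gives $\HH^1_f(\bQ,W\otimes\chi)=0$.

For $\ell\mid N$ every local class lies in $\HH^1_f$, by the shape of $P_\ell^*$. At $p$, every class coming from $\gn\otimes\chi$ lies in $\HH^1_f$, since $k\geq3$. So does every class coming from $\gb$ whose image in $\gb/\gn$ is unramified, because $\HH^1_f$ is right exact on crystalline representations. Hence $\HH^1$ vanishes for the fibre of $C_\sigma$ at this point, and for the fibre of $\mathbf C_\gn$ at $\chi\neq1$. These fibres have Euler characteristic zero and no $\HH^0$ or $\HH^3$. They are therefore acyclic.

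Thus $C_\gb\otimes\cK$ is a line in degree one. It contains the traceless part of the cocycle $\partial\rho\cdot\rho^{-1}$, whose image in $\gb/\gn$ is $\partial\log(\chi^+/\chi^-)$. On this class $e_\sigma=1$ and $e_\phi=-2\,\partial a_p/a_p$. So $C_\phi$ is generically acyclic, and $\chr C_\phi=\partial a_p\cdot\chr C_\sigma$.

Let $\mathbf C_\phi$ be the fibre of the map $\mathbf C_\gb\to\bI_\infty[-1]$ given by the first coordinate in \eqref{eq:split}. Then $\chr\mathbf C_\gn=t\cdot\chr\mathbf C_\phi$. For each height one prime $\gp$ of $\bI$, the complex $\mathbf C_\phi$ is perfect at $(\gp,t)$ and specializes to $C_\phi$. Finally, at height one primes, $\mathbf C_\gn$ is dual to the variant of $\cC$ with $T_\ell=T$. So $\cC$ is generically acyclic, and \eqref{eq:local} and Proposition \ref{prop:selmer} give $\chr\mathbf C_\gn=\Phi\prod_{\ell\mid N}P_\ell^*(\ell\Psi_\ell)\cdot\bI_\infty$. All the assertions follow.
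\end{proof}

\begin{proposition}\label{prop:lower}
We have $\varphi(N)\chr C_\sigma\subset\eta_{F_\Sigma}$. Consequently,
\[(\Phi/t)|_{t=0}\in c_N^{-1}\,\partial a_p\cdot L_p(\ad F)\cdot\bI.\]
\end{proposition}

\begin{proof}
The second assertion follows from the first by Propositions \ref{prop:level} and \ref{prop:alglead}. For the first, fix a height one prime $\gp$. Let $\cO$ be the completion of $\bI_\gp$, and put $M=\Frac(\cO)/\cO$.

\emph{Step 1: choice of lattice.} Let $V_0\subset V_\gp$ be the Galois submodule generated by $\sF^+V$. Replacing $V$ by $V_0$ enlarges $\gn$. It changes neither $\gb/\gn$ nor $V_{\ad}^+$, which is spanned by $\rho(\mathsf c)$. By (L), it can only decrease $\ord_\gp\chr C_\sigma$. We may therefore form $C_\sigma$ with $V_0$.

Modulo $\gp$, the ordinary line of $V_0$ is not stable under $G_\bQ$. So the reductions of $\gb$ and $\gn(1)$ contain no non-zero $G_\bQ$-invariant element. Hence $C_\sigma\otimes k(\gp)$ has no cohomology in degrees $0$ and $3$, and
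\[\ord_\gp\chr C_\sigma=\mathrm{length}\,\HH^1(C_\sigma\otimes M).\]
Consider the deformations to $\cO\oplus M$ of $V_0$, as a representation of $G_S$ \emph{together with} a $G_p$-stable line, in which $\chi^\pm|_{I_p}$ stay constant. Their classes form the module
\[\mathscr D=\HH^1(C_\sigma\otimes M)\oplus\Hom((\bZ/N\bZ)^\times,M),\]
where the second summand records the determinant. We must show that $\mathscr D$ has length at least $\ord_\gp\eta_{F_\Sigma}$.

Let $\bT$ be the local factor attached to $F_\Sigma$ of the Hecke algebra of level $N_\Sigma$ over $\cO$. Let $\lambda\colon\bT\to\cO$ be the augmentation, with kernel $\wp$.

\emph{Step 2: a family with a line.} Assume that $V\otimes k(\gp)$ is irreducible, or that $\chi^+\not\equiv\chi^-\bmod\gp$. We shall define a faithful fractional ideal $J$ of $\bT$ and an element $j_0\in J$ that generates $\lambda(J)$. We then put $A=\mathrm{Sym}_\bT(J)/(j_0-1)$ and extend $\lambda$ to $A$ by $j\mapsto\lambda(j)/\lambda(j_0)$. Over $A$ we construct a representation with a line that lifts $V_0$.

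In the irreducible case, the Galois representation of $\bT$ can be realized on $\bT^2$. Let $J$ be the image of $\bT^2$ in the generic unramified quotient. We take the representation $A^2$, and as line the kernel of the surjection $A^2\to J\otimes A\to A$.

In the other case, diagonalize an element of $G_p$ on which $\chi^+\not\equiv\chi^-$, with the first basis vector on the ordinary line. The matrix entries satisfy $a(g),d(g),b(g)c(g')\in\bT$. Let $J$ be generated by the $c(g)$, and choose $j_0$ of the form $c(g_1)$. Writing $[j]$ for the class of $j$ in $A$, we take
\[g\longmapsto\begin{pmatrix}a(g)&b(g)j_0\\ [c(g)]&d(g)\end{pmatrix}.\]
This is a representation, because $(bj_0)[c]=[bj_0c]=bc\,[j_0]=bc$. It is upper triangular on $G_p$. Its specialization at $\lambda$ is generated by the first basis vector, so it is $V_0$.

Each $\cO$-derivation $A\to M$ now gives an element of $\mathscr D$. The resulting cocycles are continuous, because the matrix entries are $\bI$-linear functions on the finite $\bI$-algebra through which $G_S$ acts on cohomology.

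This map to $\mathscr D$ is injective. Indeed, a derivation with trivial image kills the traces and $U_p$, so it kills $\bT$ by Proposition \ref{prop:level}. In the irreducible case the trivialization is then a scalar. So the line is constant, and the derivation kills $J$. In the other case the trivialization is upper triangular. It preserves the ratios $[c(g)]/[c(g_1)]$, and again the derivation kills $J$.

Let $J'$ be the kernel of $\lambda$ on $J$, so that $J=\cO j_0\oplus J'$. Restriction to $J'$ identifies the derivations $A\to M$ with $\Hom(J'/\wp J',M)$; the value of a derivation on $x\in\wp$ is its value on $xj_0\in J'$. The Fitting ideal of the $\bT$-module $J'$ kills $\wp J$, and hence kills $\wp$. Therefore the Fitting ideal of $J'/\wp J'$ is contained in $\eta_{F_\Sigma}\cO$. This is the required bound.

\emph{Step 3: the remaining primes.} Suppose that $V\otimes k(\gp)$ has constituents $\chi_1,\chi_2$ that agree on $G_p$. Then $p\notin\gp$, and the $\chi_i$ are Dirichlet characters unramified at $p$. Their ratio $\psi=\chi_2/\chi_1$ is odd, with $\psi(p)=1$.

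No family contributing to $\bT$ is a twist of Steinberg at any prime, since the ratios of Frobenius eigenvalues modulo $\gp$ are roots of unity. Each such family therefore has the same inertial types as $\chi_1\oplus\chi_2$ away from $p$. Its twist by $\chi_1^{-1}$ is a cuspidal family whose level is the conductor of $\psi$, and it passes through the $p$-stabilization of the Eisenstein series $E_1(1,\psi)$. By Betina--Dimitrov--Pozzi \cite[Thm.~A]{BDP}, the cuspidal eigencurve is \'etale over weight space at this point. So there is only one such family. Thus $\bT=\cO$, and $\ord_\gp\eta_{F_\Sigma}=0$.
\end{proof}

\subsection{Beilinson--Flach classes}
The elements $\Phi$ and $L_\infty(\ad F)$ are unchanged, up to units, when $\bI$ is enlarged. So we may assume that $\mu_N\subset\bI$ and that the conclusion of Theorem \ref{thm1} holds for $F^c$. Put
\[W=L_p(\ad F)^{-1}V,\qquad W^c=L_p(\ad F^c)^{-1}V^c,\]
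and define $\sF^\pm W$ and $\sF^\pm W^c$ by the same rescaling. By Proposition \ref{prop:cong}, $W$ and $W^c$ are the reflexive hulls of $e_F\cM$ and $e_{F^c}\cM$. Over $R$, we put
\begin{align*}
T&=W_1\otimes W^c_2(-\mathbf j),& T_p&=\sF^-W_1\otimes\sF^-W^c_2(-\mathbf j),\\
T_p^{\Gr}&=\sF^-W_1\otimes W_2^c(-\mathbf j),& U&=\sF^-W_1\otimes\sF^+W^c_2(-\mathbf j).
\end{align*}
Let $C^{\Gr}$ be the complex defined by $T_p^{\Gr}$ at $p$ and by $0$ at each $\ell\mid N$.

By (L), the determinant of $C^{\Gr}$ does not depend on the lattice $W^c$. To compute it on the diagonal, we may therefore use $\End(V)(1)\otimes\Psi$, with $\Hom(V,\sF^-V)(1)\otimes\Psi$ at $p$. At height one primes this datum is an extension of the datum of $\cC$ by $\bI(1)\otimes\Psi$, the latter with the identity map at $p$.

For $S=\{p\}$, the complex of this last datum over $\bZ_p[[\Gamma]]$ is Pontryagin dual to the cohomology of $\bQ_S/\bQ_\infty$ with coefficients in $\bQ_p/\bZ_p$. That cohomology is concentrated in degree zero, so the characteristic ideal is $(t^{-1})$. Each $\ell\mid N$ multiplies it by $1-\Psi_\ell$. Hence $C^{\Gr}$ is acyclic at the prime $\ker\Delta$, and \eqref{eq:euler} gives
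\begin{equation}\label{eq:diag}
\Delta(\chr C^{\Gr})=\Big(t^{-1}\Phi\prod_{\ell\mid N}\Delta(\cP_\ell)\Big).
\end{equation}

Now fix a height one prime $P$ of $R$. We make $T$ into a free datum with $r(T)=1$, using $T_p$ at $p$. For $\ell\mid N$ we take $T_\ell=T$ if $\cP_\ell\in P$, and $T_\ell=0$ otherwise.

\begin{lemma}\label{lem:hyp}
This datum satisfies the hypotheses of Theorem \ref{thm:ES} at $P$. Moreover, $C^\bullet(G_p,U)_P\simeq R_P[-1]$, and $\HH^1(G_\ell,T_\ell)_P=0$ for $\ell\mid N$.
\end{lemma}

\begin{proof}
\emph{The prime $p$.} On each of the four characters of $G_p$ in $T$, the element $\phi$ acts by a root of unity times $(a_p)_1^{\pm1}(a_p)_2^{\pm1}$. This is not $1$ in $\bJ$, since $a_p$ is not constant. If it is $1$ modulo $P$, then $P$ comes from $\bJ$, and $\Psi(\sigma)$ is transcendental over $k(P\cap\bJ)$. So none of the four characters is trivial or cyclotomic modulo $P$. This gives (loc) at $p$ for every subquotient, and the assertion about $U$. Since $C^{\Gr}$ is generically acyclic, it also gives hypothesis (1).

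\emph{The primes $\ell\mid N$.} If $P\cap\bJ\neq0$, the transcendence of $\Psi_\ell$ shows that every subquotient of $T\otimes k(P)$ has vanishing $G_\ell$-cohomology. Suppose that $P\cap\bJ=0$. Then $\HH^0(G_\ell,T\otimes k(P))$ is non-zero only if $\ell\xi\Psi_\ell\equiv1$, where $\xi$ is a Frobenius eigenvalue on the inertia invariants of $\Hom(V_2,V_1)$. The group $\HH^2$ is non-zero exactly when $\cP_\ell\in P$, that is, when $\xi'\Psi_\ell\equiv1$ for an eigenvalue $\xi'$ on the coinvariants.

Both together would force $\ell\xi=\xi'$ in $\bJ$. This is impossible, because $\Delta(\xi)\in\{\pm1,\ell\}$ and $\Delta(\xi')\in\{\pm1,\ell^{-1}\}$. So (loc) holds at $\ell$. The torsion module $\HH^1(G_\ell,T_\ell)_P$ vanishes, because $T_\ell\otimes k(P)$ has no invariants.

\emph{Hypothesis \textup{(2)}.} Comparing inertia at $p$ shows that $V_1$ is not generically a twist of $V_2$. By Goursat's lemma, $T$ is then absolutely irreducible at every prime of $R$ that meets $\bJ$ in zero.

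Let $G'$ be the absolute Galois group of $\bQ^{\mathrm{ab}}(S^{1/p^\infty})$. It is normal in $G_\bQ$ with solvable quotient, so its image is Zariski dense in $\SL_2$. For $g\in G'$ we have $\det(1-g\,|\,T)=(\tr\rho_1(g)-\tr\rho_2(g))^2$. If this always vanished, then $V_1$ and $V_2$ would be generically isomorphic on $G'$, and hence twists of each other.

\emph{Hypothesis \textup{(3)}.} It remains to bound $r$ on the constituents of $T$ over $\overline{k(P)}$. Since $T_p$ has rank one, a constituent $Z$ has $r(Z)\geq0$ unless $Z^-=0$ and $Z_p\neq0$.

Suppose that $p\notin P$. Then one of the two copies of $\bI$ injects into $k(P)$; by symmetry, say the second. If $V_1$ is reducible modulo $P$, the constituents are twists of $V_2$, which is odd. If $V_1$ is irreducible and not a twist of $V_2$, then $T$ is irreducible. Otherwise $T$ is a twist of $1\oplus(V_{\ad})_2$. In that case $\mathsf c$ is not scalar on the second summand. The first summand maps to zero in $T_p$, because the twisting isomorphism preserves the ordinary lines by Lemma \ref{lem:galois}(2).

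Suppose that $p\in P$. Both $V_i$ are irreducible modulo $P$, by Lemma \ref{lem:galois}(1). They are not twists of each other, since $\chi_1^+(\sigma)$ and $\chi_2^+(\sigma)$ are multiplicatively independent modulo $P$. So $T$ is irreducible or has two constituents of dimension two.

If $\mathsf c$ were scalar on one of these two constituents, an eigenspace of $\mathsf c$ in $\Hom(V_2,V_1)$ would be Galois stable. That eigenspace contains exactly two lines of maps of rank one, and their images are the eigenlines of $\mathsf c$ in $V_1$. So $V_1$ would be induced from a real quadratic field. The only $\bZ_p$-extension of such a field is the cyclotomic one, so the projective image of $V_1$ would be finite. But $\chi_1^+(\sigma)$ has infinite order modulo $P$.
\end{proof}

Let $\cM_X$ and $\cM_Y$ be the $\Lambda$-adic cohomology of the compact and of the open modular curves. Choose $c>1$ prime to $6Np$ with $c\not\equiv\pm1\bmod p$. For $m$ prime to $cNp$, there are Beilinson--Flach classes
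\[{}_c\mathcal{BF}_m\in\HH^1\big(\bZ[\mu_m,1/mNp],\,\cM_Y\widehat\otimes\cM_Y\widehat\otimes\bZ_p[[\bZ_p^\times]](-\mathbf j)\big)\]
with the following properties, after projection to $(F,F^c)$.
\begin{itemize}
\item[(a)] For a prime $q\nmid cmNp$, the corestriction of ${}_c\mathcal{BF}_{mq}$ is a multiple of ${}_c\mathcal{BF}_m$. Modulo $q-1$, the multiplier is a unit times the equivariant Euler factor at $q$ (\cite[Thm.~3.4.1]{LLZ}, \cite[Thm.~A]{KLZ}).
\item[(b)] The image of ${}_c\mathcal{BF}_m$ in the cohomology of $\sF^-\otimes\sF^-$ at $p$ is zero \cite[Prop.~8.1.7]{KLZ}.
\item[(c)] Apply Perrin-Riou's logarithm, which is integral \cite[\S8.2]{KLZ}, to the component of ${}_c\mathcal{BF}_1$ in $\sF^-\otimes\sF^+$. Pair the result with $\eta\otimes\omega$, where $\eta$ takes the coefficient of $F$ and $\omega$ is an isomorphism of $\sF^+$ with the cuspidal Hecke algebra. One obtains $\cL_p(F,F^c)$, times a unit and a factor depending on $c$ \cite[Prop.~10.1.1, Thm.~10.2.2]{KLZ}.
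\end{itemize}
On our branch the last factor is congruent to $c^2-1$ modulo the maximal ideal, so it is a unit.

\begin{lemma}\label{lem:integral}
After multiplication by one element of $R\setminus P$, these classes form an Euler system for the datum $T$, in the sense of \S\ref{sec:ESstatement}.
\end{lemma}

\begin{proof}
We first check that they lie in the lattice $T$. The class ${}_c\mathcal{BF}_m$ is a limit of Hecke translates of push-forwards of Siegel units along maps $Z\to Y\times Y$. Here $Y=Y_1(Np^r)$, and $Z$ is a curve finite over each factor (\cite[\S6.9]{LLZ}, \cite[\S8.1]{KLZ}). With $X=X_1(Np^r)$, the map $Z\to X\times Y$ is still finite. So the push-forward extends to $X\times Y$. The projector $e^*$ kills $\HH^0$ and $\HH^2$ of $X_{\overline\bQ}$. Hence ${}_c\mathcal{BF}_m$ comes from $\cM_X\widehat\otimes\cM_Y$. By symmetry it also comes from $\cM_Y\widehat\otimes\cM_X$.

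The Galois action on $\cM_Y/\cM_X$ is abelian. So $\cM_Y$ and $\cM_X$ have the same projection at any prime of $\bI$ of height at most one where $V$ is absolutely irreducible. As in the previous proof, at least one of the two contractions of $P$ to $\bI$ is such a prime. After multiplication by a fixed element of $\bJ\setminus P$, the classes therefore come from $T$.

Cyclotomic Iwasawa cohomology has no $\HH^0$. So the groups $\HH^1$ of $T$ and $T_p$ over our abelian fields have no $\bJ$-torsion, and (a) and (b) hold in $T$. For the same reason, $\HH^1$ of a Selmer complex is the kernel of the localization map. Finally, the primes $\ell\mid N$ split completely in the fields of \S\ref{sec:ESstatement}. By Lemma \ref{lem:hyp}, one further multiplier outside $P$ kills the localizations in all the $T_\ell$.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $L_\infty(\ad F)\in\Phi\cdot\bI_\infty$.
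\end{proposition}

\begin{proof}
Let $z$ be the bottom class of the Euler system. By Theorem \ref{thm:ES}, it lies in $\det^{-1}C(T)$ at $P$. The fibre of $C(T)_P\to C^\bullet(G_p,U)_P$ is the variant of $C^{\Gr}$ with our choice of the $T_\ell$. As in \eqref{eq:local}, its characteristic ideal at $P$ is $\chr C^{\Gr}\cdot\prod\cP_\ell^{-1}$. So the image of $z$ in $\HH^1(G_p,U)_P\simeq R_P$ lies in this ideal.

By Proposition \ref{prop:cong}, $\eta\otimes\omega$ sends a basis of $U$ to a unit times $L_p(\ad F)_1^{-1}$. Property (c) now gives
\[L_p(\ad F)_1\,\cL_p(F,F^c)\prod_{\ell\mid N}\cP_\ell\in\chr C^{\Gr}\]
at $P$. Since $P$ was arbitrary and $R$ is normal, this holds over $R$.

We apply $\Delta$ and use \eqref{eq:diag} and Proposition \ref{prop:factor}. We find that $\Phi$ divides $L_\infty(\ad F)\prod_{\ell\mid N}(1-\Psi_\ell)$. The primes dividing $1-\Psi_\ell$ correspond to characters of $\Gamma$ of finite order. The function $L_\infty(\ad F)$ has no pole at these primes, and it vanishes along $t=0$. By Proposition \ref{prop:alglead}, $\Phi$ is a unit at each of them except $(t)$, where it has a simple zero. So the product can be removed.
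\end{proof}

\subsection{Proof of the main conjecture}
\begin{proof}[Proof of Theorem \ref{thm2}]
The Selmer group is cotorsion by Propositions \ref{prop:selmer} and \ref{prop:alglead}. By Proposition \ref{prop:upper}, $L_\infty(\ad F)=u\Phi$ with $u\in\bI_\infty$. Divide by $t$, and evaluate at $t=0$ and at a point $\nu$ as in Proposition \ref{prop:anlead}. By Proposition \ref{prop:lower}, the value of $u$ there has valuation at most zero. As $\bI_\infty$ is local, $u$ is a unit.
\end{proof}

\begin{remark}\label{rem:weight}
It follows that $\varphi(N)\chr C_\sigma=\eta_{F_\Sigma}$. This is the main conjecture in the weight variable, with the conditions at $N$ relaxed; compare \cite[Thm.~3.2.1]{Mak}. The factor $\varphi(N)$ comes from deformations of the Nebentype. It does not appear in the cited statement, and it is a unit unless a prime factor of $N$ is $1$ modulo $p$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm3}]
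The form $f$ corresponds to a crystalline point $\nu$ of a family as in Theorem \ref{thm2}. We may enlarge $\cO$ so that it contains $\nu(\bI)$. The fibre of $\cC$ at the generic point of $\cO[[\Gamma]]$ has no $\HH^0$ or $\HH^3$. Near this point $\cC$ is thus given by a square matrix. Its determinant does not vanish there, by Theorem \ref{thm2} and because $\nu(L_\infty(\ad F))\neq0$. So $\cC\otimes_\nu\cO[[\Gamma]]$ is generically acyclic, with characteristic ideal generated by $\nu(L_\infty(\ad F))\prod P_\ell(\Psi_\ell)$.

We compare this complex with the one built from $V_f$, using (L). In both data $T^-$ is spanned by $\rho(\mathsf c)$, and $\sF^-$ is spanned by $F_\nu$. By Proposition \ref{prop:cong}, the two lattices $\sF^+$ are $\nu(L_p(\ad F))$ and $\eta_f$ times the projection of $\sF^+\otimes_\nu\cO$. Passing to $V_f$ therefore multiplies the characteristic ideal by $\eta_f/\nu(L_p(\ad F))$. Proposition \ref{prop:selmer} concludes the proof.
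\end{proof}

\appendix
\section{Euler systems}\label{app}

\subsection{Statement}\label{sec:ESstatement}
In this appendix, $T$ is a free Selmer datum (\S\ref{sec:complexes}) over a complete noetherian local domain $R$ with finite residue field of characteristic $p$. Let $\mathscr P_n$ be the set of primes, outside a fixed finite set containing $S$, that split completely in $K_n=\bQ(\mu_{p^n},S^{1/p^n})$. For $q\in\mathscr P_n$, fix a surjective character $\chi_q\colon G_\bQ\to\bZ/p^n$ of conductor $q$. It is trivial on $G_v$ for all $v\in S$.

Let $Q=(q_1,\dots,q_r)$ be a tuple of distinct primes of $\mathscr P_n$. Let $T_{Q,n}$ be the extension of $T$ to $R[Y_1,\dots,Y_r]/((1+Y_i)^{p^n}-1)_i$, twisted by $\prod(1+Y_i)^{-\chi_{q_i}}$. It is a datum for $S\cup Q$, with the zero module at each prime of $Q$. An \emph{Euler system} is a family of classes $z_{Q,n}\in\HH^1(C(T_{Q,n}))$ with two properties.
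\begin{itemize}
\item The class $z_{\emptyset,n}=z$ does not depend on $n$.
\item Setting the last variable to zero sends $z_{(Q,q),n}$ to a multiple of the inflation of $z_{Q,n}$. Modulo $p^n$, the multiplier is a unit times $\det(1-\Fr_q\,|\,T_{Q,n})$.
\end{itemize}

A datum $Z$ over a field $\kappa$ satisfies (loc) if, for every $v\in S$, the map $Z\to Z_v$ is onto, $Z_v$ has no $G_v$-invariants, and the kernel has no $G_v$-quotient isomorphic to $\kappa(1)$. This condition is open in families and stable under extensions. A filtration of $Z$ induces one on each $Z_v$, by taking images.

If a perfect complex $C$ is generically a line in degree one, then $\det^{-1}C$ is a free lattice $\cD(C)$ in that line.

\begin{theorem}\label{thm:ES}
Let $R$ be normal of dimension at least two, and let $P$ be a height one prime. Assume the following.
\begin{enumerate}
\item $C(T)$ is generically a line in degree one.
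\item $T\otimes\Frac R$ is absolutely irreducible, and $\det(1-g_0\,|\,T)\neq0$ for some $g_0\in G_\bQ$ fixing every $K_n$.
\item The maps $T\to T_v$ are onto at $P$, and $T\otimes\overline{k(P)}$ has a composition series whose graded pieces $Z$ satisfy \textup{(loc)} and $r(Z)\geq0$.
\end{enumerate}
Then the bottom class $z$ of any Euler system lies in $\cD(C(T))_P$.
\end{theorem}

\subsection{Patching}
Fix a non-principal ultrafilter on the positive integers. Limits, and the words ``almost all'', refer to it. A \emph{system} $\cQ$ of length $r$ is a sequence of tuples $Q_n=(q_{1,n},\dots,q_{r,n})$ of primes in $\mathscr P_n$. Put $R_r=R[[Y_1,\dots,Y_r]]$, with maximal ideal $\gm$.

Represent the complex of $T_{Q_n,n}$ over $R_r/\gm^n$ by a minimal complex of free modules. Its ranks are the dimensions of the residual cohomology groups, so they are bounded in $n$. Since $R_r$ is compact, the matrices of the differentials have limits. These define a complex $M_\cQ$ of finite free $R_r$-modules. Modulo any open ideal, it agrees with the $n$-th complex for almost all $n$.

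Cocycles, morphisms and homotopies are also given by matrices of bounded size, and they pass to the limit. So the construction respects base change, duality and exact triangles. An Euler system gives a class $z_\cQ\in\HH^1(M_\cQ)$. When $M_\cQ$ is generically a line in degree one, we write $z_\cQ$ as $u_\cQ$ times a basis of $\cD(M_\cQ)$, with $u_\cQ\in\Frac R_r$.

Let $\cQ'$ be a system of length $r'$ extending $\cQ$, and put $J=(Y_{r+1},\dots,Y_{r'})$. For $i>r$, let $e_i\in R_r$ be the limit of $\det(1-\Fr_{q_{i,n}}\,|\,T_{Q_n,n})$.

\begin{lemma}\label{lem:descent}
Inflation gives a map $M_\cQ\to M_{\cQ'}/J$, which is a quasi-isomorphism after inverting $e=\prod e_i$. Suppose that $e\neq0$ and that $M_\cQ$ is generically a line in degree one. Then so is $M_{\cQ'}$. Moreover, $u_{\cQ'}$ lies in $(R_{r'})_J$, and it reduces to $u_\cQ$ up to a unit of $R_r$.
\end{lemma}

\begin{proof}
At finite level, the cone of inflation is the sum over the new primes $q$ of the complexes $1-\Fr_q\colon T_{Q_n,n}(-1)\to T_{Q_n,n}(-1)$, placed in degrees $1$ and $2$. Since $q\equiv1\bmod p^n$, this proves the first assertion. Under the further assumptions, $(M_{\cQ'})_J$ is therefore free of rank one in degree one. Modulo $J$, the lattice $\cD(M_{\cQ'})$ becomes $e\,\cD(M_\cQ)$. By the norm relation, $z_{\cQ'}$ becomes a unit times $e\,z_\cQ$.
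\end{proof}

We call a new prime $q$ \emph{normalized} if $\chi_{q_{1,n}}(\Fr_q)=-1$. In that case $e_i$ reduces modulo $(Y_2,\dots,Y_r)$ to $\det(1-(1+Y_1)h)$, for some matrix $h$ over $R$. This is non-zero. So $e\neq0$ for every extension by normalized primes, whatever the datum and the domain $R$.

\subsection{Bockstein maps}
\begin{proposition}\label{prop:generic}
Let $\cQ$ have length $r\geq1$. Let $\gp$ be a prime of $R_r$ containing no $Y_i$, and put $\kappa=k(\gp)$. Assume that $T\otimes\kappa$ is absolutely irreducible and satisfies \textup{(loc)}. Then $M_\cQ\otimes\kappa$ has cohomology only in degrees $1$ and $2$, say of dimensions $b$ and $a$.

Moreover, there is an extension $\cQ'$ by normalized primes with the following property. Over $B=(R_{r'})_{(\gp,J)}$, the complex $M_{\cQ'}$ is represented by a matrix $B^b\to B^a$ whose entries, modulo $(\gp,J^2)$, are linearly independent linear forms in the new variables.
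\end{proposition}

\begin{proof}
Put $A=R_r/\gp$ and $\mu=1+Y_1$. Note that $\mu^2\neq1$ in $\kappa$.

\emph{Step 1: a scalar.} Let $\tau_n=\iota\,\mathsf c\,\iota\,\mathsf c^{-1}$, where $\iota$ lies in an inertia group at $q_{1,n}$ and is chosen so that $\chi_{q_{1,n}}(\tau_n)=-1$. Then $\tau_n$ acts on $T_{Q_n,n}$ by the scalar $\mu$. It fixes $\mu_{p^n}$. It also fixes the $p^n$-th roots of every rational number, because $\mathsf c$ acts by inversion on the Galois groups of these Kummer extensions.

\emph{Step 2: forgetting the local conditions.} Consider the $n$-th complexes $C$ and $C^\perp$ over $A/\gm^k$, for $k\leq n$. In degrees at most one, the kernels of their maps to global cohomology are killed by a non-zero $\delta\in A$ that does not depend on $k$ or $n$. Indeed, these kernels come from local terms in degrees at most zero. For $v\in S$ the local terms are reductions of fixed perfect complexes over $A$, which by (loc) are acyclic over $\kappa$ in those degrees. For $v=q_{i,n}$ they are killed by $Y_i$.

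The global invariants are killed by $Y_1$. Cohomology over $A$ is the inverse limit of cohomology modulo $\gm^k$. So $\HH^0$ vanishes over $\kappa$ for $M_\cQ$ and for its dual. This proves the first assertion.

\emph{Step 3: cochains.} Choose classes $x_1,\dots,x_b$ and $y_1,\dots,y_a$ in $\HH^1$ of $M_\cQ\otimes A$ and of its dual, forming bases over $\kappa$. Choose $k(n)\leq n$, tending to infinity, such that the patched complexes agree with the $n$-th ones over $A_n=A/\gm^{k(n)}$. Over $A_n$ we obtain Selmer cocycles, with global components $x_{i,n}$ and $y_{j,n}$. After multiplying the classes by $\mu^{\pm1}-1$ and subtracting coboundaries, we may assume that
\[x_{i,n}(\tau_n)=y_{j,n}(\tau_n)=0.\]
The cup product $x_{i,n}\cup y_{j,n}$ is locally a coboundary at every prime of $S\cup Q_n$. Since $\bQ$ has class number one, it is the coboundary of a cochain $\theta_{ij,n}\colon G_{S\cup Q_n}\to A_n(1)$.

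Let $\mathcal G=\prod_nG_\bQ$ and $H=\prod_nH_n$, where $H_n$ is the kernel of the action on $T_{Q_n,n}\otimes A_n$ and on $\mu_{p^n}$. Taking limits of values, we get an action of $\mathcal G$ on $T\otimes A$. In the same way we get cocycles $x_i,y_j$ and cochains $\theta_{ij}$ of the abstract group $\mathcal G$, with $d\theta_{ij}=x_i\cup y_j$.

\emph{Step 4: commutators.} The homomorphisms $x_i|_H$ are linearly independent over $\kappa$. Indeed, suppose that an $A$-linear combination $x$ vanishes on $H$. With $\tau=(\tau_n)$, we have $[\tau,g]\in H$ and $x([\tau,g])=(\mu-1)x(g)$ for all $g\in\mathcal G$. So $x$ vanishes on $\mathcal G$. For each $k$, its $n$-th component is then identically zero modulo $\gm^k$ for almost all $n$. By Step 2, the class of $x$ is killed by $\delta$, so the combination is trivial. The same argument applies to the $y_j|_H$.

The representations $T_\kappa=T\otimes\kappa$ and $T_\kappa^*(1)$ of $\mathcal G$ are absolutely irreducible. They are not isomorphic, since $\tau$ acts on them by $\mu$ and $\mu^{-1}$. The values of $(x_i,y_j)_{i,j}$ on $H$ span a subrepresentation of $T_\kappa^b\oplus T_\kappa^*(1)^a$. By Schur's lemma and the independence just proved, it is the whole space. For $h,h'\in H$, the identity $d\theta_{ij}=x_i\cup y_j$ gives
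\[\theta_{ij}(\tau[h,h'])=\theta_{ij}(\tau)+\langle x_i(h'),y_j(h)\rangle-\langle x_i(h),y_j(h')\rangle.\]
Hence there are finitely many elements $g_s=(g_{s,n})_n$ of the form $\tau[h,h']$ such that the matrices $(\theta_{ij}(g_s))_{i,j}$ span the space of all $b\times a$ matrices over $\kappa$.

\emph{Step 5: new primes.} Consider a finite Galois extension through which the $n$-th representation and cochains factor. Enlarge it to contain $K_n$, the fields of the characters $\chi_{q_{i,n}}$, and the $p^n$-th roots of the primes of $Q_n$. By Chebotarev's theorem, we may choose distinct new primes $q_{s,n}$, unramified in this extension, with Frobenius $g_{s,n}$.

These primes lie in $\mathscr P_n$ and are normalized. Their characters are trivial on $G_v$ for all $v\in S\cup Q_n$. Each $g_s$ acts on $T_\kappa$ by $\mu$. So inflation $M_\cQ\otimes\kappa\to M_{\cQ'}\otimes\kappa$ is a quasi-isomorphism, by Lemma \ref{lem:descent}. A minimal model of $M_{\cQ'}$ over $B$ is thus a matrix $B^b\to B^a$. Modulo $(\gp,J^2)$ it equals $\sum_s\beta_sY_s$, where $\beta_s\colon\HH^1\to\HH^2$ is the Bockstein map in the direction $Y_s$. It remains to show that the $\beta_s$ span $\Hom(\HH^1,\HH^2)$.

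We compute at level $n$ and drop $n$ from the notation. The cocycles $x_i$ and $y_j$ vanish on every $g_s$, so they vanish on the decomposition groups of the new primes. Hence $y_j$, extended by zero at these primes, is a cocycle of the new dual complex.

The product of the two Selmer cocycles is a compactly supported cocycle $(x_i\cup y_j,(w_v)_v)$, with $w_v=0$ at the new primes. Subtracting the coboundary of $\theta_{ij}$, we see that its class comes from the local classes $w_v-\theta_{ij}\in\HH^1(G_v,A_n(1))$. Cup products commute with connecting maps, so
\[\langle\beta_sx_i,y_j\rangle=\pm\sum_v\mathrm{inv}_v\big(\chi_{q_s}\cup(w_v-\theta_{ij})\big).\]
The old primes contribute nothing, since $\chi_{q_s}$ is trivial there. At the new primes other than $q_s$, both factors are unramified, so the term vanishes. At $q_s$, the tame symbol gives $\theta_{ij}(g_s)$ times a unit that does not depend on $i$ or $j$. Passing to the limit and using Step 4, we conclude.
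\end{proof}

\subsection{Proof of Theorem \ref{thm:ES}}
Choose $q_{1,n}\in\mathscr P_n$ whose Frobenius acts like $g_0$ on $T$ modulo the $n$-th power of the maximal ideal. This is a system $\cQ_1$ of length one. By (2), Lemma \ref{lem:descent} applies to $\emptyset\subset\cQ_1$. It also applies to all further extensions by normalized primes, and we consider only such systems.

\emph{Step 1: primes above zero.} Let $\cQ$ have length $r\geq1$. Let $\gp$ be a height one prime of $R_r$ that contains no $Y_i$ and meets $R$ in zero. We claim that $u_\cQ$ has no pole at $\gp$.

By (3) and openness, (loc) holds generically. So Proposition \ref{prop:generic} applies, with $b=a+1$. The ring $B$ is regular, and the entries of the matrix form part of a regular system of parameters. The initial forms of its maximal minors are the maximal minors of a generic $a\times(a+1)$ matrix, which have no common factor. Hence $\HH^2(M_{\cQ'})$ vanishes at every height one prime of $B$. At such a prime $\cD(M_{\cQ'})=\HH^1(M_{\cQ'})$, so $u_{\cQ'}$ is integral there. Thus $u_{\cQ'}\in B$, and Lemma \ref{lem:descent} proves the claim.

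\emph{Step 2: the prime generated by $P$.} We claim that there is a system $\cQ$ for which $u_\cQ$ has no pole at $PR_r$.

The composition series in (3) spreads out over a dense open subset of the spectrum of a finite extension of $R/P$. After shrinking this subset, all fibres of the graded pieces are absolutely irreducible and satisfy (loc). Choose a prime of dimension one in it, and let $\cO$ be the normalization of the quotient. This is a complete discrete valuation ring with finite residue field. Saturating the filtrations, we get a filtration of the datum $T\otimes\cO$ with free graded data $Z_1,\dots,Z_m$.

Apply Proposition \ref{prop:generic} over $\cO$ with $\gp=0$, first to $Z_1$, then to $Z_2$, and so on, extending the system each time. As $b-a=r(Z_i)\geq0$, the matrix obtained for $Z_i$ has rank $a$. So the patched complex of $Z_i$ is generically concentrated in degree one. By Lemma \ref{lem:descent}, it remains so after the later extensions.

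For the final system $\cQ$, the complex $M_\cQ\otimes\cO[[Y_1,\dots,Y_r]]$ is therefore generically concentrated in degree one. Its generic point lies over a prime of $R_r$ containing $PR_r$. Hence $M_\cQ$ is free of rank one in degree one at $PR_r$, and the claim follows.

\emph{Step 3: descent.} For this system, consider a height one prime contained in $(P,Y_2,\dots,Y_r)$. It is $PR_r$, or some $(Y_i)$ with $i\geq2$, or a prime as in Step 1. The element $u_\cQ$ has no pole at any of them, by Step 2, Lemma \ref{lem:descent} and Step 1 respectively. Since $R_r$ is normal, $u_\cQ$ is integral at $(P,Y_2,\dots,Y_r)$. By Lemma \ref{lem:descent}, $u_{\cQ_1}$ has no pole at $PR_1$.

The same argument now shows that $u_{\cQ_1}$ is integral at $(P,Y_1)$. Therefore $u_\emptyset\in R_P$, which is the assertion of the theorem.\qed

\end{document}
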